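\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fr}{\mathfrak}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Isomonodromic deformations and semistability]{Isomonodromic
deformations and semistability in exponential rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\rho$ be a complex representation of rank $r$ of the fundamental group
of a closed surface of genus $g\geq 2$. Each point $t$ of the Teichm\"uller
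space $\mathrm{Teich}_g$ determines a holomorphic vector bundle $E_t$ with
a holomorphic connection of monodromy $\rho$. We show that there is an
absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item If $r\leq e^{cg}$, then $E_t$ is semistable for all $t$ outside a
proper closed analytic subset of $\mathrm{Teich}_g$.
\item The same holds for flat principal $G$--bundles, where $G$ is
connected reductive and $\dim G\leq e^{cg}$.
\end{enumerate}
Nothing is assumed about the monodromy. Landesman and Litt proved (1) for
$r<2\sqrt{g+1}$, and gave counterexamples of exponential rank. The least
rank in which the question of Biswas, Heu and Hurtubise has a negative
answer for holomorphic connections is therefore exponential in the genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and let
$\rho:\pi_1(\Sigma)\to\GL_r(\CC)$ be a representation. A complex structure
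$t\in\mathrm{Teich}_g$ turns the local system of $\rho$ into a holomorphic
vector bundle $E_t$ of degree zero with a holomorphic connection. These
bundles form the \emph{universal isomonodromic deformation} of any one of
them.

The Riemann--Hilbert problem is concerned with the bundles that can carry a
given monodromy. On the sphere, Bolibruch and Kostov showed that every
irreducible monodromy comes from a logarithmic connection on the trivial
bundle (see \cite{AB}). In higher genus, Esnault and Viehweg proved the
same statement with ``semistable'' in place of ``trivial'' \cite{EV}. In
both results the curve is fixed and the exponents at the poles are
adjusted. One may instead move the curve, which is the only freedom left
when there are no poles. Biswas, Heu and Hurtubise \cite{BHH} asked:

\emph{Does a flat bundle become semistable after a general isomonodromic
deformation?}

Heu had shown that it does for irreducible connections of rank two
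\cite{He}. A positive answer in all ranks is asserted in \cite{BHH}, but
Landesman and Litt found that the answer depends on the rank.

\begin{theorem}[{\cite[\S1.3 and Example 5.1.6]{LL}}]\label{thmLL}
\mbox{}
\begin{enumerate}
\item If $r<2\sqrt{g+1}$, then $E_t$ is semistable for general $t$.
\item For every $g\geq 2$ there is an irreducible $\rho$, of rank at most
exponential in $g$, such that no $E_t$ is semistable.
\end{enumerate}
\end{theorem}

Ramirez-Cote recently obtained stability for irreducible connections of
rank $r<2\sqrt g$, and lists the true threshold as an open problem
\cite{RC}. We determine its order of growth (see Section \ref{SecMain}).

\begin{theorem}\label{Result}
There is an absolute constant $c>0$ such that the following hold for all
$g\geq2$.
\begin{enumerate}
\item Let $\rho:\pi_1(\Sigma)\to\GL_r(\CC)$ be any representation with
$r\leq e^{cg}$. Then there is a proper closed analytic subset
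$\mathcal Y\subset\mathrm{Teich}_g$ such that $E_t$ is semistable for all
$t\notin\mathcal Y$.
\item The same holds for the principal $G$--bundles given by any
homomorphism $\pi_1(\Sigma)\to G$, where $G$ is a connected complex
reductive group with $\dim G\leq e^{cg}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
Let $r(g)$ be the least rank of a flat bundle on a compact Riemann surface
of genus $g$ that has no semistable isomonodromic deformation. There are
absolute constants $c,C>0$ with $e^{cg}<r(g)\leq e^{Cg}$.
\end{corollary}

\begin{corollary}\label{cor2}
If $r\leq e^{cg}$, and $\rho$ underlies a polarizable complex variation of
Hodge structure for all $t$ in a nonempty open subset of
$\mathrm{Teich}_g$, then $\rho$ is unitary.
\end{corollary}

Unlike \cite{LL} and \cite{RC}, we treat only connections without poles.
We do not prove stability, estimate the codimension of $\mathcal Y$, or
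optimize $c$.

The arguments of \cite{BHH}, \cite{LL} and \cite{RC} rest on the first
order obstruction to deforming a subbundle. Ours takes place on the Zariski
closure of the mapping class group orbit of $\rho$. Cut $\Sigma$ into two
halves. We show in Section \ref{SecOrbit} that, at a suitable generic point
of the orbit closure, the semisimple part of the monodromy group of each
half splits into two factors. In one factor the mapping class group of the
half has a finite orbit. In the other, simple loops take a Zariski dense
set of values. Sections \ref{SecFinite} and \ref{SecDense} prove
semistability in these two cases, and Section \ref{SecBorder} glues the
halves. The exponential range appears because the failure of the splitting
is measured by a dimension, at most $r^2$, which can be halved at the cost
of a bounded number of handles.

Several ideas are borrowed. The twist deformations are those of Goldman
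\cite{Go}. The determinant in Lemma \ref{twist} is modelled on the
expansions of tau functions in \cite{GL}. The use of a thickened diagonal
in Section \ref{SecFinite} is inspired by Keel's proof that the relative
dualizing sheaf is not semiample \cite{Ke}; a related finiteness theorem
for closed surfaces is in \cite{BKMS}. Lemma \ref{halve} is a martingale
argument in nonpositive curvature, in the spirit of \cite{Stu}. Lemma
\ref{stall} is an infinitesimal form of the small doubling principle of
additive combinatorics, and Lemma \ref{velocity} is a form of the isotropy
of the Steinberg variety \cite{CG}. Orbit closures for automorphism groups
of free groups are studied, by other methods, in \cite{Ge} and \cite{CDM}.

\section{Local systems on a bordered surface}\label{SecBorder}

\subsection{Blocks and simple loops}\label{SecLoops}

Let $A_h$ be the boundary connected sum of $h$ one-holed tori, called its
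handles. We use an interval of the boundary as base point. The fundamental
group $F_h$ is free on $a_1,b_1,\ldots,a_h,b_h$, and the boundary loop is
$\partial=\prod a_ib_ia_i^{-1}b_i^{-1}$. The mapping class group
$\Gamma_h$ acts on $F_h$ and fixes $\partial$. Orbits of $\Gamma_h$ will
always be orbits of homomorphisms, not of conjugacy classes.

A \emph{block} is a subsurface bounded by a separating arc and a segment of
the base interval. A block $B$ gives subgroups $F_B\subset F_h$ and
$\Gamma_B\subset\Gamma_h$. Blocks of the same genus are equivalent under
$\Gamma_h$. The handles with indices in an interval $J$ form a block, also
denoted by $J$, and we identify the block $[1,k]$ with $A_k$.

A \emph{simple loop} is an element of $F_h$ represented by a nonseparating
embedded arc. The simple loops are the elements $\varphi(a_1)^{\pm1}$,
$\varphi\in\Gamma_h$. Each is freely homotopic to a nonseparating simple
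closed curve. We shall use the following facts.
\begin{itemize}
\item The $a_i$, $i\in J$, lie in one orbit of $\Gamma_J$.
\item The orbit of $a_i$ under $\Gamma_{\{i\}}$ contains $b_i^{-1}$ and all
$a_ib_i^n$. In particular, a homomorphism with finite orbit sends simple
loops to elements of finite order.
\item A nonempty product of elements $a_i$ or $b_i^{-1}$ with strictly
increasing indices is a simple loop.
\end{itemize}

\subsection{Good local systems}

Identify the interior of a compact surface with boundary with a punctured
compact Riemann surface. A local system $V$ then has a Deligne extension,
whose exponents have real parts in $[0,1)$. These real parts make it a
parabolic bundle of parabolic degree zero. We say that $V$ is
\emph{semistable} if this parabolic bundle is. We say that $V$ is
\emph{good} if it is semistable for some complex structure.

Semistability fails on a closed analytic subset in any family with constant
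local monodromy. So a good local system is semistable for a general complex
structure. The parabolic bundle is an exact functor of $V$, compatible with
tensor products and finite coverings. The usual properties of semistable
parabolic bundles therefore give the following.

\begin{lemma}\label{formal}
Fix the complex structure. Semistable local systems include the unitary
ones, and are closed under subquotients, extensions, duals and tensor
products. Semistability is preserved and detected by pullback to a finite
covering. If $\End V$ is semistable, then so is $V$.
\end{lemma}

\begin{lemma}\label{glue}
Let a simple closed curve separate $\Sigma$ into two surfaces. If a local
system on $\Sigma$ is good on both, then $E_t$ is semistable for some $t$.
\end{lemma}

\begin{proof}
Choose complex structures for which the two restrictions are semistable.
Near each puncture the surface is a half cylinder with coordinate
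$y+i\theta$. Truncate both at $y=T$ and glue them, obtaining a Riemann
surface $X_T$.

On the cylinder the connection is $d+(L_s+L_n)d\theta$, where $L_s$ and
$L_n$ are commuting constant matrices, semisimple and nilpotent. Rescaling
a Jordan basis by powers of a positive function $m(y)$ gives a metric for
which the connection, in a unitary frame, is
$$
d+(L_s+L_n/m)\,d\theta+(m'/m)\,L_0\,dy ,
$$
with $L_0$ real and diagonal. If $m'=O(1)$ and $m''=O(1/m)$, then the Chern
curvature $\Theta$ is $O(m^{-2})\,dy\,d\theta$. On each punctured surface
take $m=y$, and extend the metric to the rest of the surface. Flat sections
grow or decay like powers of $y$, so this metric induces the parabolic
structure defined above. On $X_T$ take for $m$ a smoothing of
$\min(y,2T-y)$. The integral of $|\Theta|$ over $y_0\leq y\leq 2T-y_0$ is
then $O(1/y_0)$, uniformly in $T$.

Suppose that on every $X_T$ there is a subbundle of positive degree, with
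orthogonal projection $\pi_T$. The Chern--Weil formula gives
$$
\int_{X_T}\tr(\pi_T\, i\Theta)-\int_{X_T}|\bar\partial\pi_T|^2\ \geq\ 2\pi .
$$
So the energies of the $\pi_T$ are bounded. A subsequence converges, weakly
in $W^{1,2}_{\rm loc}$, to a weakly holomorphic subbundle on each punctured
surface. These are holomorphic subbundles \cite{UY}. By the uniform bound
on $\Theta$ and lower semicontinuity of the energy, their Chern--Weil
degrees are finite and have sum at least $1$. A subbundle of finite
Chern--Weil degree extends over the puncture, and this degree is its
parabolic degree \cite[Lemma 6.2]{Si1}. This contradicts semistability.
\end{proof}

\subsection{Twisting along a curve}

Let $V$ be a local system on $A_h$, and let $\gamma$ be a nonseparating
simple closed curve with holonomy $x$. If $s$ commutes with $x$, we can cut
$V$ along $\gamma$ and reglue it by $s$. Call the result $V_s$.

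\begin{lemma}\label{twist}
Let $s$ lie in the Zariski closure of the group generated by $x$. If $V$ is
not good, then $V_s$ is not good.
\end{lemma}

\begin{proof}
Suppose that $V_s$ is semistable on the punctured Riemann surface $X$.
Semistability depends on the weights only through the position of their
partial sums relative to the integers. So we may replace them by rational
weights, the same for all local systems with this boundary monodromy. A
parabolic bundle with rational weights is semistable if and only if, for
some parabolic bundle $W\neq0$, the bundle underlying its tensor product
with $W$ has no cohomology \cite{BD}. Fix such a $W$ for $V_s$. Let
$\mathcal G$ be the resulting bundle without cohomology, and let $n$ be its
rank.

Choose a thin annulus $q_0\leq|z|\leq 1$ in $X$ homotopic to $\gamma$, and
let $X^\circ$ be the closure of its complement. Trivialize $W$ near the
annulus. Trivialize the flat bundle there so that its flat sections are
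$z^{-L}v$, where $L$ is a polynomial in $x$ with $e^{2\pi iL}=x^{\pm1}$.

For $0<|q|<1$, glue the annulus $|q|\leq|z|\leq1$ to $X^\circ$. Extend
$\mathcal G|_{X^\circ}$ over it using the identity on one circle and a
matrix $\mu\in\GL_n(\CC)$ on the other. A global section of the new bundle
is a holomorphic section $f$ on $X^\circ$ whose two boundary values have
Fourier coefficients related by $f_{-,j}=q^j\mu f_{+,j}$. Normalize the
frames so that $V$ corresponds to $\mu=q^L$, and $V_s$ to $\mu=sq^L$.

The global sections form the kernel of the operator
$$
f\longmapsto\sum_{j\geq0}(f_{-,j}-q^j\mu f_{+,j})z^j+
\sum_{j<0}(f_{+,j}-q^{-j}\mu^{-1}f_{-,j})z^j ,
$$
defined on holomorphic sections with $L^2$ boundary values. It is Fredholm
of index $\chi(\mathcal G)=0$. It has the form
$P+Q-\sum_{j\geq0}q^jK_j$, where $P$ is a fixed invertible operator, $Q$ is
fixed of finite rank, and the $K_j$ are uniformly bounded linear functions
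of $(\mu,\mu^{-1})$ of rank at most $2n$. So the cohomology is nonzero
exactly at the zeros of the Fredholm determinant
$$
\tau(q,\mu)=\det\Bigl(1+P^{-1}\bigl(Q-\textstyle\sum_j q^jK_j\bigr)\Bigr)
=\sum_{m\geq0}q^m\tau_m(\mu).
$$
Each $K_j$ occurs at most $2n$ times in a term of the determinant. Hence
$\tau_m$ is a polynomial of degree $O(\sqrt{m+1})$ in $(\mu,\mu^{-1})$. By
Cauchy's estimates, its coefficients grow at most exponentially with $m$.

The Zariski closure of $\exp(\CC L)$ is the product of a torus and
$\exp(\CC L_n)$, where $L=L_s+L_n$ is the Jordan decomposition. Write
$s=s_0\exp(vL_n)$ accordingly. Expanding in characters $\chi$ of the torus
gives
\begin{equation}\label{series}
\tau(e^w,se^{wL})=\sum_{m,\chi}\chi(s_0)\,e^{(m+d\chi(L_s))w}\,
P_{m,\chi}(w+v).
\end{equation}
Here the $P_{m,\chi}$ are polynomials independent of $s$, and both $\chi$
and $\deg P_{m,\chi}$ have size $O(\sqrt{m+1})$. So the series converges
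absolutely for real $w\ll0$, and is an asymptotic expansion as
$w\to-\infty$.

Since $V$ is not good, \eqref{series} vanishes identically for $s=1$.
Therefore, for each $\lambda\in\CC$, the finitely many $P_{m,\chi}$ with
$m+d\chi(L_s)=\lambda$ have sum zero. For the given $s$, the number
$\chi(s_0)$ depends only on $d\chi(L_s)$ modulo $\mathbb Z$. So
\eqref{series} vanishes for this $s$ as well, first for real $w\ll0$ and
then for $\operatorname{Re}w<0$. At $w=\log q_0$ this contradicts the
choice of $W$.
\end{proof}

\subsection{Deformations with fixed boundary monodromy}

Let $\fr h$ be a complex semisimple Lie algebra, and put $H=\Aut(\fr h)$. A
point of $\mathrm{Hom}(F_h,H)=H^{2h}$ is regarded as a local system with
fibre $\fr h$.

\begin{lemma}\label{dense}
If $h\geq5$, then the good points are dense, for the usual topology, in
every fibre of the map $H^{2h}\to H$, $\sigma\mapsto\sigma(\partial)$.
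\end{lemma}

\begin{proof}
Fix a point $\sigma$ and a complex structure. The orbits of $F_h$ on the
simple ideals of $\fr h$ can be treated separately. The local system of one
orbit is the direct image, from a connected finite covering $A'$, of a
local system of simple Lie algebras $\fr s$. By Lemma \ref{formal}, it is
enough to approximate the latter by semistable ones, keeping the boundary
monodromies fixed up to inner automorphisms.

Let $S$ be the simply connected group of $\fr s$. As $\pi_1(A')$ is free,
the monodromy lifts to $S\rtimes\mathrm{Out}(\fr s)$. A homomorphism from
$F_k$ to $\mathbb Z/p$ can be concentrated on one handle by a mapping
class, and $\mathrm{Out}(\fr s)$ is a subgroup of the symmetric group on
three letters. So we can choose standard generators of $\pi_1(A')$ such
that the first three handles map into $S$. Let $\mathcal H$ be the variety
of homomorphisms with the same projection to $\mathrm{Out}(\fr s)$, and
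with boundary monodromies $c_j$ in the same $S$--conjugacy classes.

We claim that $\mathcal H$ is irreducible. By the Frobenius formula, the
number of solutions of $[a,b][a',b']=z$ in $S(\mathbb F_q)$ is
$|S(\mathbb F_q)|^3\sum_\chi\chi(z)/\chi(1)^3$. Moreover
$\sum_{\chi\neq1}\chi(1)^{-2}\to0$ as $q\to\infty$ \cite[Theorem 1.1]{LS}.
By the Lang--Weil estimates, all fibres of the double commutator map
$S^4\to S$ are irreducible of dimension $3\dim S$. Hence this map is flat.
The map which forgets the first two handles presents $\mathcal H$ as its
pullback to an irreducible variety, and the claim follows.

It remains to find one semistable point of $\mathcal H$. Write
$c_j=k_j\exp(2\pi iB_j)$, where $k_j$ is the elliptic part of $c_j$, and
$B_j\in\fr s$ is fixed by $k_j$ and has purely imaginary eigenvalues.
Conjugate the $k_j$ into a maximal compact subgroup. Choose the images of
all handles but the first in this subgroup, in the prescribed components,
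with the third handle generating a dense subgroup of the identity
component. Every element of a connected compact semisimple group is a
commutator, so we can solve for the first handle. This gives a unitary
connection $\nabla$ with boundary monodromies $k_j$, whose adjoint local
system has no invariants.

The Deligne extension of that adjoint system has no holomorphic sections,
since such sections are bounded and hence flat. By Serre duality there is a
logarithmic one-form $\Phi$, with values in it, which near the $j$--th
puncture equals $(-B_j+O(|z|^\epsilon))\,dz/z$ in the unitary norm. The
connection $\nabla+\Phi$ has the same parabolic bundle as $\nabla$, so it
is semistable. Radial transport for $\nabla-B_j\,dz/z$ grows at most like a
power of $|\log|z||$. The term $O(|z|^\epsilon)$ can therefore be removed
by a local gauge transformation. Thus $\nabla+\Phi$ has boundary
monodromies conjugate to the $c_j$, and is a point of $\mathcal H$.
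\end{proof}

\section{Representations with a finite orbit}\label{SecFinite}

\begin{proposition}\label{finite}
Let $h\geq3$, and let $\sigma:F_h\to\GL_n(\CC)$ have a finite orbit under
$\Gamma_h$. Then the composition factors of $\sigma$ are unitary.
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is irreducible. Its determinant has finite
order by Section \ref{SecLoops}, so it is enough to show that $\End\sigma$
is unitary.

Let $\Gamma'\subset\Gamma_h$ be a normal subgroup of finite index fixing
$\sigma$. Extend $\sigma$ to $F_h\rtimes\Gamma'$, trivially on $\Gamma'$,
and induce to $F_h\rtimes\Gamma_h$. Let $W$ be an irreducible summand whose
restriction to $F_h$ contains $\sigma$. The group $F_h\rtimes\Gamma_h$ is
the mapping class group of $A_h$ with one marked point. It is a central
extension of the pure mapping class group $\mathrm{Mod}_{h,2}$. So $\End W$
is a semisimple representation of $\mathrm{Mod}_{h,2}$. It has finite image
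on $\Gamma_h$, which consists of the classes supported outside a disc
containing both marked points.

Take a family $\mathcal C\to S$ of smooth curves of genus $h$, over a
smooth projective curve, whose monodromy has finite index in
$\mathrm{Mod}_h$. Such a family exists by the Lefschetz theorem, because
the boundary of the Satake compactification of the moduli space with level
structure has codimension two. Put $Z=\mathcal C\times_S\mathcal C$, with
diagonal $\Delta$. Let $\mathcal V$ be the direct sum of the local system
$\End W$ on $Z\setminus\Delta$ and its pullback under the interchange of
the factors. It is semisimple, and has finite monodromy on a punctured
tubular neighbourhood of $\Delta$.

By Selberg's lemma, the monodromy of $\mathcal V$ becomes torsion free on a
finite covering of $Z\setminus\Delta$. We take this covering to be Galois
over the quotient by the interchange. It extends to a finite map $Y\to Z$
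with $Y$ smooth and projective. The local system extends to $Y$, and is
trivial near the reduced preimage $\widetilde\Delta$ of $\Delta$.

Let $\theta$ be the Higgs field of a harmonic metric on it \cite{Si2}. The
form $\eta=i\tr(\theta\wedge\theta^*)$ is closed, semipositive and Galois
invariant. The pullback of $\theta$ to $\widetilde\Delta$ is zero. So the
class of $\eta$ comes from a symmetric class on $Z$ that vanishes on
$\Delta$. By the Leray spectral sequence, a symmetric class has the form
$p_1^*\nu+p_2^*\nu+2a[\Delta]$. Vanishing on $\Delta$ forces
$\nu=a\,c_1(\omega)$, where $\omega=\omega_{\mathcal C/S}$. Thus $[\eta]$
is the pullback of
$$
a\,c_1(\mathcal L),\qquad \mathcal L=p_1^*\omega\otimes p_2^*\omega\,(2\Delta).
$$
If $a=0$, then $\eta=0$, so $\theta=0$ and $\mathcal V$ is unitary, as
required. Suppose that $a\neq0$.

If $w$ is a local equation of $\widetilde\Delta$, then $\theta$ lies in the
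ideal $(w,dw)$. So $\eta$ lies in the ideal $(\bar w,d\bar w)$. The
Dolbeault complex modulo $(w^m,\bar w,d\bar w)$ is a fine resolution of
$\mathcal O_{m\widetilde\Delta}$. Therefore $[\eta]$ vanishes in
$H^1(\Omega^1_Y\otimes\mathcal O_{m\widetilde\Delta})$ for every $m$.
Taking the trace, the Atiyah class of $\mathcal L$ vanishes in
$H^1(\Omega_Z^1\otimes\mathcal O_{3\Delta})$. So there is a connection
$\mathcal L\to\mathcal L\otimes\Omega^1_Z\otimes\mathcal O_{3\Delta}$.

Use it to extend the canonical trivialization of $\mathcal L|_\Delta$ to
$3\Delta$, along the fibres of $p_2$, and then symmetrize. A symmetric
section of $\mathcal L|_{3\Delta}$ equal to $1$ on $\Delta$ is a
holomorphic family of projective structures on the fibres of
$\mathcal C\to S$. Its difference with the family of Fuchsian structures is
a smooth family of quadratic differentials, and so defines a $(1,0)$--form
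on $S$. By Zograf and Takhtajan \cite{ZT}, the $\bar\partial$ of this form
is a nonzero constant multiple of the pullback of the Weil--Petersson form.
This contradicts Stokes' theorem.
\end{proof}

\section{Representations with dense values on simple loops}\label{SecDense}

Let $\fr h$ and $H=\Aut(\fr h)$ be as before, with Killing form
$\langle\,,\rangle$. Fix an integer $m\geq1$. Call $x\in H$
\emph{admissible} if it is semisimple, its fixed space
$\fr c_x\subset\fr h$ has the least dimension occurring on its component,
and $x^m$ is not the identity on any simple ideal.

We recall some standard facts (see \cite{St}). Admissible elements form a
Zariski dense open subset of $H$. For such an $x$, the space $\fr c_x$ is
the Lie algebra of a torus, and it has nonzero projection to every simple
ideal. Elements near $x$ can be conjugated, holomorphically, into
$x\exp(\fr c_x)$. Let $p_x$ be the orthogonal projection onto $\fr c_x$.
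The span of the $\fr c_x$ over one component is an ideal, hence all of
$\fr h$. So
\begin{equation}\label{span}
\text{if $p_xv=0$ for general $x$ in a component of $H$, then $v=0$.}
\end{equation}

\begin{lemma}\label{proj}
Let $v,\nu\in\fr h$, where $v$ has nonzero projection to every simple
ideal. If $\langle p_xv,\nu\rangle=0$ for all admissible $x$ in a component
of $H$, then $\nu=0$.
\end{lemma}

\begin{proof}
Suppose that $\nu$ has a nonzero projection $\nu_1$ to a simple ideal
$\fr s$, and let $v_1$ be the projection of $v$. Fix $x$, and let $q$ be
the restriction to $\fr s$ of the form $\langle p_x\cdot,\cdot\rangle$. For
an inner automorphism $y$ of $\fr s$ we have
$\langle p_xyv,y\nu\rangle=0$. As a function of $y$, this is the sum of
$q(yv_1,y\nu_1)$, a matrix coefficient of the adjoint representation, and a
constant.

The Cartan square of $\fr s$ occurs once in $\mathrm{Sym}^2\fr s$.
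Projection to it is restriction of quadratic forms to the minimal nilpotent
orbit. The product $v_1\nu_1$ is nonzero on this orbit, which is
irreducible and spans $\fr s$. So is $q$. Indeed, $q$ factors through the
orthogonal projection to a Cartan subalgebra of $\fr s$, and is nonzero and
semidefinite on the real span of the coroots. It is therefore nonzero on
the coroot of some long root. This coroot is the projection of a nilpotent
element of the corresponding $\fr{sl}_2$. Hence the function above has a
nonzero isotypic part for the Cartan square, a contradiction.
\end{proof}

\begin{proposition}\label{criterion}
Let $h\geq5$, let $\KK\supset\CC$ be algebraically closed, and let
$\sigma:F_h\to H(\KK)$ be a homomorphism. Let $B_1,\ldots,B_4$ be
consecutive intervals of handles, starting with the first handle. Let
$\mathcal A_j$ be the $\Gamma_{B_j}$--orbit of the $a_i$, $i\in B_j$.
Assume that the Zariski closure of each $\sigma(\mathcal A_j)$ contains a
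component of $H$.

Then there is a Zariski open set $\mathcal O\subset H^{2h}$, defined over
$\CC$ and containing $\sigma$, with the following property. A point
$\sigma'\in\mathcal O(\CC)$ is good, provided that every root of unity
which is an eigenvalue of an element of $\sigma'(F_h)$ has order dividing
$m$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $u\in Z^1(F_h,\fr h_\KK)$ be a cocycle for $\sigma$.
Suppose that
\begin{equation}\label{vanish}
p_{\sigma(\gamma)}u(\gamma)=0
\end{equation}
for all nonseparating simple closed curves $\gamma$ which miss one of the
$B_j$ and have $\sigma(\gamma)$ admissible. We show that $u$ is a
coboundary.

View $(u,\sigma)$ as a homomorphism to $\fr h\rtimes H$. Let $Z_j$ be an
irreducible component of the closure of the image of $\mathcal A_j$ that
dominates a component of $H$. Apply \eqref{vanish} to the simple loops in
$\mathcal A_1\mathcal A_2\mathcal A_3$. We get $p_{xy}(v+xv')=0$ whenever
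$(v,x)\in\overline{Z_1Z_2}$, $(v',y)\in Z_3$ and $xy$ is admissible. By
\eqref{span}, $x$ determines $v$. So $\overline{Z_1Z_2}$, $Z_1$ and $Z_2$
all have dimension $\dim H$.

It follows that $Z_1$ is stable under right multiplication by
$Z_2Z_2^{-1}$. Hence it is a coset of a connected subgroup that maps
isomorphically onto $H^0$. By Whitehead's lemma, after changing $u$ by a
coboundary this subgroup is $H^0$. Then $v$ is constant on $Z_1$, and it is
zero by \eqref{vanish} and \eqref{span}.

Now let $\beta$ be $a_i$ or $b_i^{-1}$. If $i\notin B_1$, apply
\eqref{vanish} to the loops in $\mathcal A_1\beta$; by \eqref{span} we get
$u(\beta)=0$. If $i\in B_1$, use in turn the loops in $\beta\mathcal A_2$.
So $u=0$.

\emph{Step 2.} A finite set $\mathcal S$ of curves suffices in Step 1. Let
$\gamma\in\mathcal S$ miss $B_j$. Choose an arc outside $B_j$ which crosses
$\gamma$ once and has its ends at the base point of $B_j$. Closing it up
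with the arcs of $\mathcal A_j$ gives simple closed curves $\gamma'$
meeting $\gamma$ once. Their holonomies, based at the crossing, are dense
in some component of $H$. Choose finitely many, with admissible holonomy in
that component, such that the $p_{\sigma(\gamma')}$ span the same space as
all the $p_x$ on the component.

These admissibility and spanning conditions are Zariski open. So is the
condition that $\fr h$ has no invariants and that \eqref{vanish} for
$\gamma\in\mathcal S$ characterizes coboundaries. Together they define
$\mathcal O$.

\emph{Step 3.} Suppose that $\sigma'$ is as in the statement and is not
good. Let $\mathcal F\subset H^{2h}$ be the set of points with the same
value on $\partial$. The points of $\mathcal F$ that are not good form a
closed analytic subset. Let $X$ be a local irreducible component of it at
$\sigma'$, and let $\sigma''\in X\cap\mathcal O$ be a very general point.

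For each curve $\gamma$ chosen in Step 2, let $\fr t_\gamma$ be the Lie
algebra of the Zariski closure of the group generated by
$\sigma''(\gamma)$. Any multiplicative relation among the eigenvalues of
$\sigma''(\gamma)$ holds identically on $X$. This has two consequences.
\begin{itemize}
\item[(a)] We have $p_{\sigma''(\gamma)}u(\gamma)\in\fr t_\gamma$ for every
cocycle $u$ tangent to $X$ at $\sigma''$.
\item[(b)] The space $\fr t_\gamma$ has nonzero projection to every simple
ideal. Otherwise $\sigma'(\gamma)$ would have finite order on a nonzero
ideal, and this order would divide $m$.
\end{itemize}
By Lemma \ref{twist}, infinitesimal twists along $\gamma$ by elements of
$\fr t_\gamma$ are tangent to $X$. For a pair $\gamma,\gamma'$ as in Step
2, (a) now gives
$$
p_{\sigma''(\gamma')}\fr t_\gamma\subset\fr t_{\gamma'},\qquad
p_{\sigma''(\gamma)}\fr t_{\gamma'}\subset\fr t_\gamma .
$$
So if $v\in\fr t_\gamma$, and $\nu\in\fr c_{\sigma''(\gamma)}$ is
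orthogonal to $\fr t_\gamma$, then $\langle p_xv,\nu\rangle=0$ on a whole
component. By (b) and Lemma \ref{proj},
$\fr t_\gamma=\fr c_{\sigma''(\gamma)}$ for all $\gamma\in\mathcal S$.

The Zariski tangent space of $\mathcal F$ is $H^1(A_h,\partial A_h;\fr h)$,
which is dual to $H^1(A_h;\fr h)$. Under this duality, the twist along
$\gamma$ by $v$ is the functional $u\mapsto\pm\langle v,u(\gamma)\rangle$.
By the definition of $\mathcal O$, the twists along curves of $\mathcal S$
span this tangent space. So $X$ contains a neighbourhood of $\sigma''$ in
$\mathcal F$. This contradicts Lemma \ref{dense}.
\end{proof}

\section{Tangent spaces to orbit closures}\label{SecOrbit}

Fix a homomorphism $\rho:F_g\to\GL_r(\CC)$. Put $\fr g=\fr{gl}_r$ and
$N=r^2$, and equip $\fr g$ with the trace form $\langle\,,\rangle$. For a
subspace $X$, write $\rad X=X\cap X^\perp$, and let $\rk X=\dim X/\rad X$
be the rank of the form on $X$. The letter $C$ denotes positive absolute
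constants, which may change from line to line.

\subsection{Random subspaces}

Let $R\subset\GL_r^{2g}$ be the Zariski closure of the $\Gamma_g$--orbit of
$\rho$. The group $\Gamma_g$ permutes the finitely many irreducible
components of $R$. Choose one uniformly at random. Let $\sigma$ be its
generic point, regarded as a representation over an algebraic closure $\KK$
of its function field. Probabilities and expectations $\EE$ refer to this
choice. An element $\gamma\in F_g$ acts on $\fr g_\KK$ through
$\mathrm{Ad}\,\sigma(\gamma)$.

A \emph{random subspace} $X$ is a rational map from each component of $R$
to a Grassmannian of $\fr g$. It has \emph{level} $k$ if
$X(\sigma\circ\varphi)=X(\sigma)$ for all $\varphi\in\Gamma_k$. It then
also has every lower level. Put
$$
d(X,Y)=\EE\bigl(\dim(X+Y)-\dim(X\cap Y)\bigr),\qquad
\delta(X)=d(X,a_1X).
$$
Then $d$ is a metric. Sums, intersections, $\rad$ and $\EE\rk$ are
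Lipschitz for it, with constant at most $2$. If $X$ has level $k$, then
$d(X,\gamma X)=\delta(X)$ for every simple loop $\gamma$ of $A_k$.

For a block $B$, consider the Zariski closure over $\KK$ of the
$\Gamma_B$--orbit of $\sigma$. It is smooth at $\sigma$, because its
singular locus is invariant. Its tangent space at $\sigma$ is a space of
cocycles $U_B\subset Z^1(F_g,\fr g_\KK)$, defined over the function field.
These cocycles vanish on every loop fixed by $\Gamma_B$, and $U_B$
increases with $B$. Put
$$
T_B(\gamma)=\{u(\gamma):u\in U_B\},\qquad
\fr N_B=\sum_{\gamma\in F_B}T_B(\gamma).
$$
The value of $T_B(\gamma)$ at $\sigma\circ\varphi$ is the value of
$T_{\varphi B}(\varphi\gamma)$ at $\sigma$. The space $\fr N_B$ is an
$F_B$--stable subspace of the Lie algebra of the Zariski closure of
$\sigma(F_B)$. We abbreviate
$$
T_k(\gamma)=T_{[1,k]}(\gamma),\qquad T_k=T_k(a_1),\qquad
r_k=\EE\rk T_k,\qquad s_k=\EE\rk\fr N_{[1,k]} .
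$$
Both $r_k$ and $s_k$ are nondecreasing in $k$.

\begin{lemma}\label{escape}
Let $X$ have level $k$, and put
$$
f_k(X)=\delta(X)+\EE\dim\bigl((T_k+X)/X\bigr).
$$
With probability at least $1-4f_k(X)$, the space $X$ is $F_k$--stable and
contains $\fr N_{[1,k]}$.
\end{lemma}

\begin{proof}
The elements $\gamma\in F_k$ with $\gamma X=X$ and $T_k(\gamma)\subset X$
form a subgroup $\Lambda$. Each simple loop lies outside $\Lambda$ with
probability at most $f_k(X)$. If some $a_i$ is outside $\Lambda$, then so
are at least half of the nonempty increasing subproducts of
$a_1\cdots a_k$, as one sees by inserting or deleting the first such $a_i$.
The same holds for $b_1^{-1}\cdots b_k^{-1}$. So if $\Lambda\neq F_k$, it
misses at least a quarter of a fixed finite set of simple loops.
\end{proof}

\subsection{Almost invariant subspaces}

\begin{lemma}\label{halve}
For every $\epsilon>0$ there is an integer $\ell$, depending only on
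$\epsilon$, with the following property. If $X$ has level $k>\ell$, then
there is a random subspace $Y$ of level $k-\ell$ with
$$
d(X,Y)\leq C\delta(X),\qquad \delta(Y)\leq\epsilon\,\delta(X).
$$
\end{lemma}

\begin{proof}
Any two decreasing $\mathbb R$--filtrations of a finite dimensional vector
space are split by a common basis. Their distance is the Euclidean distance
between the two vectors of weights. The resulting metric space is the
product of $\mathbb R$ with the Euclidean cone over a spherical building,
so it is complete and CAT(0) \cite[II.3.14, II.10A]{BH}. Let $\mathbb X$ be
the product of these spaces for $\fr g$ over the function fields of the
components of $R$. Give it the metric $|x-y|$ whose square is the expected
squared distance. It is complete and CAT(0), and $F_g\rtimes\Gamma_g$ acts
on it by isometries.

Let $x\in\mathbb X$ be fixed by $\Gamma_k$, and put $D=|x-a_1x|^2$. We
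claim that there is a point $x'$ fixed by $\Gamma_{k-8}$ with
\begin{equation}\label{step}
|x-x'|^2\leq D,\qquad |x'-a_1x'|^2\leq D/2 .
\end{equation}
Put $x_k=x$. Recursively, let $x_{j-1}$ be the nearest point projection of
$a_jx_j$ to the closed convex set fixed by $\Gamma_{\{j\}}$. Put
$v_j=|a_jx_j-x_{j-1}|^2$. The group $\Gamma_{j-1}$ commutes with $a_j$ and
with $\Gamma_{\{j\}}$. So, by induction, $x_j$ is fixed by $\Gamma_j$.

For $i\leq j$, the point $(a_i\cdots a_{j-1})^{-1}x$ is fixed by
$\Gamma_{\{j\}}$. The Pythagorean inequality for projections gives
$$
|x-a_i\cdots a_jx_j|^2\geq|x-a_i\cdots a_{j-1}x_{j-1}|^2+v_j .
$$
As $a_i\cdots a_k$ is a simple loop, we obtain
$$
D=|x-a_i\cdots a_kx|^2\geq|x-x_{i-1}|^2+v_i+\cdots+v_k .
$$
So for some $j$ with $k-7\leq j\leq k$ we have $v_j\leq D/8$ and
$|x-x_j|^2\leq D$. An element of $\Gamma_{\{j\}}$ sends $a_j$ to $a_jb_j$,
and it fixes $x_j$ and $x_{j-1}$. Hence $|a_jb_jx_j-x_{j-1}|^2=v_j$, and so
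$|x_j-b_jx_j|^2\leq4v_j\leq D/2$. All simple loops of $A_j$ displace $x_j$
equally. This proves \eqref{step}, with $x'=x_j$.

Write $\delta=\delta(X)$. Let $x$ be the filtration with weight $1$ on $X$
and weight $0$ on the quotient, so that $D=\delta$. After $n$ applications
of \eqref{step} we get a point $y$, fixed by $\Gamma_{k-8n}$, with
$|x-y|^2\leq12\delta$ and $|y-a_1y|^2\leq2^{-n}\delta$. For
$t\in[\frac13,\frac23]$, let $y^t$ be the subspace of weight at least $t$.
Then $d(X,y^t)\leq9|x-y|^2$.

Choose a basis splitting $y$ and $a_1y$, with weights $\alpha_i$ and
$\beta_i$. Then $\delta(y^t)$ is the expected number of $i$ for which $t$
separates $\alpha_i$ from $\beta_i$. The expected number of $i$ with
$\alpha_i$ or $\beta_i$ in $[\frac14,\frac34]$ is at most $32|x-y|^2$. Any
other $i$ contributes only if $|\alpha_i-\beta_i|\geq\frac12$. By the
Cauchy--Schwarz inequality,
$$
\int_{1/3}^{2/3}\delta(y^t)\,dt\leq
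\sqrt{32}\,|x-y|\,|y-a_1y|+2|y-a_1y|^2\leq C2^{-n/2}\delta .
$$
Take $n$ large and $Y=y^t$ for a suitable $t$.
\end{proof}

The next lemma says that $T_k$ is almost invariant wherever its dimension
changes slowly with $k$.

\begin{lemma}\label{stall}
Let $Y$ have level $k\geq\ell+2$, and put $y_j=\EE\dim(T_j+Y)$. Then there
are $k'\in[k-\ell,k-1]$ and a random subspace $Z$ of level $k'$ with
$$
\delta(Z)+d(Z,T_{k'}+Y)\leq
C\Bigl(\frac{y_k-y_{k-\ell}}{\ell}+\delta(Y)\Bigr).
$$
\end{lemma}

\begin{proof}
By the pigeonhole principle we may assume that $\ell=1$. Write
$X\approx X'$ when $d(X,X')\leq C(y_k-y_{k-1}+\delta(Y))$. Put
$T(\gamma)=T_k(\gamma)+Y$. If $\gamma$ is a simple loop of a block
$B\subset A_k$ of genus $j$, then $\EE\dim(T_B(\gamma)+Y)$ is within
$\delta(Y)$ of $y_j$. Since $u(a_1a_k)=u(a_1)+a_1u(a_k)$, we have
$$
T_k(a_1)\supset T_{k-1}(a_1)\subset T_k(a_1a_k)\supset
a_1T_{[2,k]}(a_k)\subset a_1T_k(a_k).
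$$
Adding $Y$ and comparing expected dimensions, we get
$T(a_1)\approx a_1T(a_k)$. The pairs $(a_1,a_2)$ and $(a_2,a_k)$ are
equivalent to $(a_1,a_k)$ under $\Gamma_k$. So also
$T(a_1)\approx a_1T(a_2)$ and $T(a_2)\approx a_2T(a_k)$.

Put $Z=T(a_k)$, which has level $k-1$. The three relations give
$Z\approx T(a_2)\approx a_2Z$. This bounds $\delta(Z)$. Finally,
$Z\approx a_1Z\approx T(a_1)\approx T_{k-1}+Y$.
\end{proof}

\subsection{The trace form}

We now bound the rank of the trace form on the tangent spaces of a large
block in terms of a small block. A tangent vector $u$ to $R$ at $\sigma$ is
the same as a derivation $D_u$ of $\KK$ over $\CC$, through
$u(\gamma)=D_u\sigma(\gamma)\,\sigma(\gamma)^{-1}$. For $\xi\in\fr g_\KK$
and $x\in\GL_r(\KK)$, put $d\xi(x)=\xi-x\xi x^{-1}$. Put also
$$
L_u(x)=\sum_\lambda\frac{D_u\lambda}{\lambda}\,e_\lambda ,
$$
where $e_\lambda$ is the spectral projector of $x$ for the eigenvalue
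$\lambda$. Differentiating the multiplicative relations among the
eigenvalues shows that $L_u(x)$ lies in the Lie algebra of the Zariski
closure of the group generated by the semisimple part of $x$.

Let $P\subset\GL_r(\KK)$ be a parabolic subgroup, with Lie algebra $\fr p$
and nilradical $\fr u=\fr p^\perp$. Choose $y$ such that $y^{-1}Py$ is
defined over $\CC$. The coset $(D_uy)y^{-1}+\fr p$ does not depend on $y$.
We call its elements \emph{velocities} of $P$ along $u$. If $\xi$ is one
and $x\in P$, then $(D_ux)x^{-1}-d\xi(x)\in\fr p$.

\begin{lemma}\label{velocity}
Let $x\in P$, and let $\xi,\zeta$ be velocities of $P$ along $u,v$. Assume
that $D_ux=0$ and $d\xi(x)\in\fr u$. Put $v'=(D_vx)x^{-1}-d\zeta(x)$. Then
$\langle\xi,v'-L_v(x)\rangle=0$.
\end{lemma}

\begin{proof}
The functional $\langle\xi,\cdot\rangle$ on $\fr p$ is invariant under $x$.
So the pairing does not depend on the choice of $\zeta$.

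Choose $y$ such that $y^{-1}Py$ is block upper triangular and the block
diagonal part of $y^{-1}xy$ is in multiplicative Jordan form, with
unipotent part defined over $\CC$. Use the velocities given by $y$. They
satisfy $d\xi(x)\in\fr u$ and $v'-L_v(x)\in\fr u$. As any other $\xi$
differs from this one by an element of $\fr p$, it is enough to treat this
choice.

Let $\mathsf B'\subset P$ be the conjugate by $y$ of the upper triangular
group; it contains $x$. Let $\mathsf B$ be a Borel subgroup containing $x$
and defined over the algebraic closure of the field generated over $\CC$ by
the entries of $x$. By the Bruhat decomposition, the pair
$(\mathsf B,\mathsf B')$ is conjugate to a pair defined over $\CC$. So the
two subgroups have common velocities $\xi_1$ and $\zeta_1$ along $u$ and
$v$. Since $D_u$ kills the field of definition of $\mathsf B$, we have
$\xi_1\in\fr b$. Also $\xi-\xi_1$ and $\zeta-\zeta_1$ lie in $\fr b'$.

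The element $n=(D_vx)x^{-1}-d\zeta_1(x)-L_v(x)$ lies in $\fr b$ and in the
nilradical of $\fr b'$. It therefore lies in the nilradicals of both. Hence
$\langle\xi,v'-L_v(x)\rangle=\langle\xi,n\rangle=\langle\xi_1,n\rangle=0$.
\end{proof}

\begin{proposition}\label{quad}
Let $k+m=g$, with $k\geq4$ and $m\geq0$, and put $s_0=0$. Then
$$
2r_{k-2}-r_k\leq s_{m+3}+8(s_{m+3}-s_m).
$$
\end{proposition}

\begin{proof}
Consider the blocks $S=[k+1,g]$ and $S^+=[k-2,g]$, and put
$\Delta=\rk\fr N_{S^+}-\rk\fr N_S$.

\emph{Step 1: the shape of tangent vectors on $S^+$.} Let $M$ be a Levi
subgroup of the Zariski closure $G^+$ of $\sigma(F_{S^+})$. Let $P$ be the
stabilizer of a composition series of $\KK^r$ for $G^+$. Put
$\fr q=\fr N_{S^+}+\fr u$. Then $\fr q=\fr n\oplus\fr u$, where $\fr n$ is
an $M$--stable ideal of the Lie algebra $\fr m$ of $M$.

This ideal is algebraic. To see it, project the $\Gamma_{S^+}$--orbit of
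$\sigma|F_{S^+}$ to $M/[M^0,M^0]$, whose identity component is a torus. The
projected orbit lies in a finitely generated group. By Laurent's theorem
\cite{La}, its Zariski closure is a finite union of cosets of subtori. So
the projection of $\fr n$ to the centre of $\fr m$ is the Lie algebra of a
subtorus. Thus $\fr n$ is the Lie algebra of a connected normal subgroup
$M_1$ of $M$, and $\dim\fr n=\rk\fr N_{S^+}$.

The projection of the orbit closure to $M/M_1$ has zero differential at
every point of the orbit. So the representation $F_{S^+}\to M/M_1$ has a
finite orbit.

Conjugate $M$ and $P$ simultaneously to groups defined over $\CC$. For
every tangent vector $u$ of $R$, this gives a velocity $\xi$ of $P$ such
that $u-d\xi$ has values in $\fr m+\fr u$ on $F_{S^+}$. The image of this
cocycle in $\fr m/\fr n$ is the derivative of the representation into
$M/M_1$. We claim that it is a coboundary. Embed $M/M_1$ in some $\GL_n$
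over $\CC$. By Proposition \ref{finite}, traces are bounded, hence locally
constant, on the complex variety of representations fixed by a given
subgroup of finite index in $\Gamma_{S^+}$. Our representation is
semisimple, so it is conjugate in $\GL_n(\KK)$ to one defined over $\CC$.
Its derivative is then a coboundary in $\fr{gl}_n$, hence in the direct
summand $\fr m/\fr n$.

So for every $u$ there is a velocity $\xi$ of $P$ such that
\begin{equation}\label{shape}
u':=u-d\xi\quad\text{has values in $\fr q$ on $F_{S^+}$.}
\end{equation}
We choose $\xi$ linearly in $u$. It may still be changed by elements of
$\fr q$.

\emph{Step 2: a quadrilateral.} Consider the simple loops
$$
\gamma_1=a_{k-2},\qquad\gamma_2=a_{k-1},\qquad
\gamma_3=a_{k-2}a_{k-1}a_k,\qquad\gamma_4=a_k^{-1},
$$
so that $\gamma:=\gamma_1\gamma_2=\gamma_3\gamma_4$. They are represented
by disjoint arcs. Cutting $A_k$ along $\gamma_2$ and $\gamma_3$ leaves a
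connected surface of genus $k-2$, in which $\gamma_1$ is a nonseparating
arc with adjacent ends. So $\gamma_1$ is a simple loop of a block
$B\subset A_k$ of genus $k-2$ disjoint from $\gamma_2$ and $\gamma_3$.
Likewise, $\gamma_2$ is a simple loop of a block $B'\subset A_k$ of genus
$k-2$ disjoint from $\gamma_1$ and $\gamma_4$.

We study the pairing $\langle u(\gamma),v(\gamma)\rangle$ on
$U_B\times U_{B'}$. It is the trace pairing between the subspaces
$T_B(\gamma_1)$ and $\gamma_1T_{B'}(\gamma_2)$ of $T_k(\gamma)$. Passing to
$T_k(\gamma)/\rad T_k(\gamma)$, we see that its rank is at least
$$
\rk T_B(\gamma_1)+\rk T_{B'}(\gamma_2)-\rk T_k(\gamma).
$$
The expectation of this is $2r_{k-2}-r_k$. It remains to show that the rank
is at most $\dim\fr n+8\Delta$.

\emph{Step 3: normalizing the velocity.} Let $G_0$ be the Zariski closure
of the image of the group generated by $F_S$, $\gamma_2$ and $\gamma_3$.
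Let $M_0$ be a Levi subgroup of $G_0$, and put $\fr n_0=\fr m_0\cap\fr q$.
This is a Levi subalgebra of the algebraic ideal $\fr g_0\cap\fr q$, which
contains $\fr N_S$. So the trace form is nondegenerate on $\fr n_0$, and
$\dim\fr n-\dim\fr n_0\leq\Delta$.

Let $u\in U_B$. It vanishes on $F_S$, $\gamma_2$ and $\gamma_3$. By
\eqref{shape}, $d\xi(x)\in\fr q$ for all $x\in G_0$. Changing $\xi$ by an
element of $\fr q$, linearly in $u$, we make it invariant under $M_0$ and
orthogonal to $\fr n_0$.

We claim that, for each $x\in G_0$, the map
$u\mapsto d\xi(x)\in\fr q/\fr u$ has rank at most $\Delta$. As
$d\xi(xy)=d\xi(x)$ for $y\in M_0$, we may assume that $x$ lies in the
unipotent radical of $G_0$. For $y\in M_0$ we have
$\tr(d\xi(x)\,xy)=\tr(d\xi(xy)\,xy)=0$. By linearity,
$\tr(d\xi(x)\,xy)=0$ for all $y\in\fr n_0$. The functionals
$z\mapsto\tr(zxy)$, $y\in\fr n_0$, are defined on $\fr q/\fr u$. On
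$\fr n_0$ they equal $z\mapsto\tr(zy)$, because $x-1$ lies in the radical
of the algebra spanned by $G_0$. So they impose $\dim\fr n_0$ independent
conditions, and the claim follows.

For $i=2,3$, choose $x_i\in G_0$ such that the semisimple part of
$\sigma(\gamma_i)$ lies in $x_iM_0x_i^{-1}$. On a subspace of $U_B$ of
codimension at most $4\Delta$ we have
$$
d\xi(\sigma(\gamma_i))\in\fr u,\qquad d\xi(x_i)\in\fr u\qquad(i=2,3).
$$
Let $u$ lie in this subspace. Let $v$ be any tangent vector, with velocity
$\zeta$ and $v'=v-d\zeta$. The simple loop $\gamma_i$ has finite order in
$M/M_1$. So $L_v(\sigma(\gamma_i))$ lies in $\fr q$, and hence in
$x_i\fr n_0x_i^{-1}$. It is therefore orthogonal to $x_i\xi x_i^{-1}$, and
so to $\xi$. Lemma \ref{velocity} now gives
\begin{equation}\label{side1}
u'(\gamma_i)\in\fr u,\qquad\langle\xi,v'(\gamma_i)\rangle=0\qquad(i=2,3).
\end{equation}
In the same way, for $v$ in a subspace of $U_{B'}$ of codimension at most
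$4\Delta$, with $\zeta$ suitably normalized,
\begin{equation}\label{side2}
\zeta-\gamma_i\zeta\in\fr u,\qquad
\langle\zeta,u'(\gamma_i)\rangle=0\qquad(i=1,4).
\end{equation}

\emph{Step 4: the cup product.} For any two cocycles put
$$
\Omega(u,v)=\langle u(\gamma_1),\gamma_1v(\gamma_2)\rangle-
\langle u(\gamma_3),\gamma_3v(\gamma_4)\rangle .
$$
Let $\epsilon_1=\epsilon_2=1$ and $\epsilon_3=\epsilon_4=-1$. The relation
$\gamma_1\gamma_2=\gamma_3\gamma_4$ gives
$$
\Omega(d\xi,v)=-\sum_i\epsilon_i\langle\xi,v(\gamma_i)\rangle,\qquad
\Omega(u,d\zeta)=\sum_i\epsilon_i\langle u(\gamma_i),\gamma_i\zeta\rangle .
$$
Hence
$$
\Omega(u,v)-\Omega(u',v')=\sum_i\epsilon_i\bigl(\langle
u(\gamma_i),\gamma_i\zeta\rangle-\langle\xi,v'(\gamma_i)\rangle\bigr).
$$
Take $u$ and $v$ in the two subspaces of Step 3. The terms with $i=2,3$
vanish by \eqref{side1}, since $u(\gamma_i)=0$. For $i=1,4$ we have
$v'(\gamma_i)=\gamma_i\zeta-\zeta$. The expression in parentheses is then
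$\langle u'(\gamma_i),\gamma_i\zeta\rangle$, which vanishes by
\eqref{side2}. Therefore
$$
\langle u(\gamma),v(\gamma)\rangle=\Omega(u,v)=\Omega(u',v')=
\langle u'(\gamma_1),\gamma_1v'(\gamma_2)\rangle .
$$
The last pairing factors through $\fr q/\fr u$, so it has rank at most
$\dim\fr n$.
\end{proof}

\subsection{Stabilization}

From now on $g$ exceeds an absolute constant, and $w=3\lfloor g/90\rfloor$.
A quantity is called \emph{negligible} if it is at most $CN^2e^{-g/C}$. For
$X$ of level $k$ put
$$
e_k(X)=\delta(X)+d(X,\,T_k+\rad X).
$$
Thus $f_k(X)\leq e_k(X)$. Our aim is to make $e_k(X)$ negligible.

For $j\leq k$, the space $T_j\cap X$ is within $e_k(X)$ of $T_j$. Its rank
equals that of $(T_j\cap X)+\rad X$, and is at most the dimension of its
image in $X/\rad X$. It follows that
\begin{equation}\label{down}
|\EE\rk X-r_k|\leq Ce_k(X),\qquad
e_j(X)\leq Ce_k(X)+r_k-r_j\quad(j\leq k).
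\end{equation}

\begin{lemma}\label{sandwich}
There are a negligible $\tau\geq0$ and an absolute constant $C_0\geq1$ such
that
\begin{enumerate}
\item $r_k\leq s_w+\tau$ for $k\leq g-w$;
\item $s_w\leq r_k+C_0e_k(X)+\tau$ for $k\geq2w$ and every $X$ of level
$k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $G(m)=r_{g-m}-s_m$. Proposition \ref{quad} and monotonicity give
$G(m+3)\leq8(G(m)-G(m+3))$. So $G(w)\leq(8/9)^{w/3}N$, which proves (1).

For (2), put $f=f_k(X)$ and fix a small $\epsilon>0$. Lemma \ref{halve}
gives $Y$ with $d(X,Y)\leq Cf$ and $\delta(Y)\leq\epsilon f$. For all
$j\leq k$, the space $T_j+Y$ is within $Cf$ of $X$. So Lemma \ref{stall},
with $\ell\geq1/\epsilon$, gives $Z$ of some level $k'$ with
$f_{k'}(Z)\leq C\epsilon f$ and $d(X,Z)\leq Cf$. Choose $\epsilon$ so that
$f_{k'}(Z)\leq f/2$. Then $k-k'$ is bounded by an absolute constant.

Iterating, we obtain $X^+$ of level $w$ with $d(X,X^+)\leq Cf$ and
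$f_w(X^+)\leq CNe^{-g/C}$. By Lemma \ref{escape},
$s_w\leq\EE\rk X^++4Nf_w(X^+)$. Now use \eqref{down}.
\end{proof}

\begin{lemma}\label{improve}
For every $\epsilon>0$ there is an integer $\ell$, depending only on
$\epsilon$, with the following property. If $X$ has level $k\geq\ell+2$,
then there are $k'\in[k-\ell,k-1]$ and $X'$ of level $k'$ with
$$
e_{k'}(X')\leq\epsilon\,\bigl(e_k(X)+r_k-r_{k-\ell}\bigr).
$$
\end{lemma}

\begin{proof}
Assume that $\epsilon<1$. Let $\ell$ be large enough for one application of
Lemma \ref{halve} and two applications of Lemma \ref{stall} with windows of
length $\lceil1/\epsilon\rceil$. Put $E=e_k(X)+r_k-r_{k-\ell}$. By
\eqref{down}, the space $T_j+\rad X$ is within $CE$ of $X$ for all
$j\in[k-\ell,k]$.

Apply Lemma \ref{halve} to $\rad X$. We get $Y$ with $d(Y,\rad X)\leq CE$
and $\delta(Y)\leq C\epsilon E$. Then Lemma \ref{stall} gives $Z$, of some
level $j$, with
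$$
\delta(Z)+d(Z,T_j+Y)\leq C\epsilon E .
$$
In particular $d(Z,X)\leq CE$. So $Y'=\rad Z$ also satisfies
$d(Y',\rad X)\leq CE$ and $\delta(Y')\leq C\epsilon E$. Applying Lemma
\ref{stall} to $Y'$, we get $X'$ of level $k'<j$ with
$$
\delta(X')+d(X',T_{k'}+Y')\leq C\epsilon E .
$$

Since $T_{k'}\subset T_j$, the space $T_{k'}\cap Z$ is within
$C\epsilon E$ of $T_{k'}$. Hence $W=(T_{k'}\cap Z)+Y'$ is within
$C\epsilon E$ of $X'$. As $W\subset Z$, we have $Y'\subset\rad W$, and so
$W=(T_{k'}\cap Z)+\rad W$. It follows that $e_{k'}(X')\leq C\epsilon E$.
Finally, rename $\epsilon$.
\end{proof}

\begin{theorem}\label{split}
Assume that $g\geq C\log(2r)$, for a sufficiently large $C$. Let
$h=\lfloor g/2\rfloor$ or $\lceil g/2\rceil$, and let $B_1,\ldots,B_4$ be
the first four consecutive intervals of $3w$ handles. Let $\fr k$ be the
Lie algebra of the Zariski closure of $\sigma(F_h)$. With probability
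greater than $1/2$, the semisimple quotient of $\fr k$ is a direct sum of
$F_h$--stable ideals $\fr h_1\oplus\fr h_2$ such that
\begin{enumerate}
\item $F_h\to\Aut(\fr h_1)$ satisfies the hypothesis of Proposition
\ref{criterion};
\item $F_h\to\Aut(\fr h_2)$ has a finite orbit under $\Gamma_h$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k\leq g-w$ put $n_k=s_w+\tau-r_k$. It is nonincreasing in $k$, and it
is nonnegative by Lemma \ref{sandwich}(1). Take $\epsilon=1/(4C_0)$ in
Lemma \ref{improve}, and let $\ell$ be the resulting absolute constant.

Start with $X_0=0$ at level $k_0=g-w$, and apply Lemma \ref{improve}
repeatedly. We get $X_t$ of level $k_t$, where $1\leq k_t-k_{t+1}\leq\ell$.
The errors $E_t=e_{k_t}(X_t)$ satisfy $E_0\leq N$ and
$E_{t+1}\leq\epsilon(E_t+n_{k_t-\ell})$. By induction,
\begin{equation}\label{error}
E_t\leq2^{-t}N+2\epsilon\,n_{k_t-\ell}.
\end{equation}
Let $2w+\ell\leq k\leq g-2w$, and take the first $t$ with $k_t\leq k$. Then
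$k_t\geq k-\ell$ and $t\geq w/\ell$. By Lemma \ref{sandwich}(2) and
\eqref{error},
$$
n_k\leq n_{k_t}\leq C_0E_t+2\tau\leq
\tfrac12n_{k-2\ell}+C_02^{-w/\ell}N+2\tau .
$$
Iterating this from $k=3w$ downwards shows that $n_{3w}$ is negligible. So
all $n_k$ with $k\geq3w$ are negligible.

Now take $X=X_t$ for the first $t$ with $k_t\leq g-2w$. We have
$k_t\geq h\geq12w$. By \eqref{error} and \eqref{down}, both $e_h(X)$ and
$e_{3w}(X)$ are negligible. Choose $i_j\in B_j$. The pair $(B_j,a_{i_j})$
is equivalent to $([1,3w],a_1)$ under $\Gamma_h$. Together with Lemma
\ref{escape}, this shows that the following holds outside an event of
negligible probability: $X$ is $F_h$--stable, it contains $\fr N_{[1,h]}$,
and
$$
X=T_{B_j}(a_{i_j})+\rad X\qquad(j=1,\ldots,4).
$$
The exceptional probability is less than $1/2$ by the assumption on $g$.

Outside this event, $X\cap\fr k$ is an $F_h$--stable ideal of $\fr k$. Let
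$\fr h_1$ be its image in the semisimple quotient, and let $\fr h_2$ be the
complementary ideal. Since $T_{B_j}(a_{i_j})\subset\fr k$, we have
$$
X\cap\fr k=T_{B_j}(a_{i_j})+(\fr k\cap\rad X).
$$
The ideal $\fr k\cap\rad X$ is solvable, by Cartan's criterion. So
$T_{B_j}(a_{i_j})$ maps onto $\fr h_1$. This says that evaluation at
$a_{i_j}$, from the closure of the $\Gamma_{B_j}$--orbit to
$\Aut(\fr h_1)$, is a submersion at $\sigma$, and (1) follows.

The space $\fr N_{[1,h]}$ maps to zero in $\fr h_2$. So the map from the
closure of the $\Gamma_h$--orbit to $\Aut(\fr h_2)^{2h}$ has zero
differential at $\sigma$, hence at every point of the orbit. This gives
(2).
\end{proof}

\section{Flat connections and semistability of the underlying
bundle}\label{SecMain}

\subsection{Vector bundles}

\begin{proof}[Proof of Theorem \ref{Result}(1)]
The points $t$ for which $E_t$ is not semistable form a closed analytic
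subset, so it is enough to find one point outside it. The case $r=1$ is
trivial. For $r\geq2$ and $c$ small enough, the assumption of Theorem
\ref{split} holds.

Identify $A_g$ with the complement of a disc in $\Sigma$, and regard $\rho$
as a representation of $F_g$. Replacing $\rho$ by a point of its
$\Gamma_g$--orbit only changes the marking. Put $h=\lfloor g/2\rfloor$. By
Lemma \ref{glue}, it is enough to find a point of the orbit that is good on
both blocks $[1,h]$ and $[h+1,g]$.

The second block is equivalent to $[1,g-h]$ under $\Gamma_g$. So the
conclusion of Theorem \ref{split} holds for each block with probability
greater than $1/2$. Fix a component $R_0$ of $R$ on which it holds for
both. The points of the orbit are Zariski dense in $R_0$. It therefore
suffices to show that, for each block, those in a suitable nonempty Zariski
open subset of $R_0$ are good. We treat $[1,h]$; the other block is treated
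in the same way.

Identify $\fr h_1$ and $\fr h_2$ with Lie algebras defined over $\CC$, and
spread out the Zariski closure of $\sigma(F_h)$. We obtain a variety $R'$
with a dominant generically finite map to $R_0$, a subgroup scheme
$\mathcal K\subset\GL_r\times R'$ containing the tautological image of
$F_h$, and a homomorphism
$$
\mathcal K\longrightarrow\Aut(\fr h_1)\times\Aut(\fr h_2).
$$
After shrinking $R'$, on every fibre this homomorphism is surjective on Lie
algebras and its kernel has solvable identity component. A point of $R'$
over a point $\rho'$ of the orbit gives two representations
$\sigma_i:F_h\to\Aut(\fr h_i)$.

The generic $\sigma_2$ is fixed by a subgroup of finite index in
$\Gamma_h$, and so is every specialization. Hence $\sigma_2$ is semistable
for every complex structure, by Proposition \ref{finite} and Lemma
\ref{formal}.

The eigenvalues of elements of $\sigma_1(F_h)$ are eigenvalues of elements
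of $\mathrm{Ad}\,\rho(F_g)$. They have degree at most $r^2$ over a fixed
finitely generated field. So the roots of unity among them have order
dividing an integer $m$ that depends only on $\rho$. Apply Proposition
\ref{criterion} with this $m$. After shrinking $R'$ again, $\sigma_1$ is
good.

Choose a complex structure for which $\sigma_1$ is semistable. Pass to a
finite covering on which $\rho'$ has values in the identity component
$\mathcal K^0$ of the fibre of $\mathcal K$. Let $W$ be a composition
factor of $\CC^r$ for $\mathcal K^0$. The kernel of
$\mathcal K^0\to\Aut(\fr h_1)\times\Aut(\fr h_2)$ acts on $W$ by scalars.
So $\End W$ is a subquotient of a sum of tensor products of $\fr h_1$,
$\fr h_2$ and their duals. By Lemma \ref{formal}, each $W$ is semistable,
and so is $\rho'|F_h$. This completes the proof.
\end{proof}

\subsection{Principal bundles and the corollaries}

A principal $G$--bundle is semistable if and only if its adjoint vector
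bundle is \cite{RR}. So Theorem \ref{Result}(2) follows by applying (1) to
the adjoint representation.

Corollary \ref{cor1} combines Theorem \ref{Result}(1) with Theorem
\ref{thmLL}(2).

For Corollary \ref{cor2}, choose $t$ in the given open set with $E_t$
semistable. By Griffiths' curvature formula, the degree of each step of the
Hodge filtration is a positive multiple of the squared $L^2$ norm of its
second fundamental form. So all these forms vanish. The Hodge metric is
then flat, and $\rho$ is unitary. \qed

\end{document}
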